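\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\numberwithin{equation}{section}
\def\qed{\hfill\rule{1.0ex}{1.0ex}\medskip}
\def\proof{\noindent{\bf Proof}. }
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\Var{\operatorname{Var}}

\begin{document}

\title{\Large A characterization of the local statistics of the zeros of para-orthogonal polynomials with stationary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the polynomials generated by
\[
R_{n+1}(z)=\big[(1+ic_{n+1})z+(1-ic_{n+1})\big]R_n(z)-4d_{n+1}zR_{n-1}(z),
\]
where the real sequence $\{c_n\}$ and the positive chain sequence $\{d_n\}$ are jointly stationary. We determine all point processes of density one that can be the limit of the rescaled zeros of $R_n$. They are the mixtures of the clock process and the projections of unit strips of planar point processes invariant under translations and hyperbolic scalings. Every such projection is attained with ergodic coefficients. The same characterization holds for para-orthogonal polynomials with stationary Verblunsky coefficients. No independence, mixing, moment or localization hypothesis is needed. As consequences, singular spectrum forces a number variance of at least $(3/(8\pi^2)-o(1))\log L$, which is sharp in order, and the $\mathrm{Sine}_\beta$ processes with $\beta>2$ never occur.
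\end{abstract}

\noindent Keywords: Para-orthogonal polynomials, Chain sequences, Ergodic Verblunsky coefficients, Point processes, Number variance.\\

\noindent 2020 Mathematics Subject Classification: 42C05, 47B80, 60G55.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The arrangement of the zeros of orthogonal polynomials on the scale of their mean spacing is known for several classes of ergodic coefficients. Independent coefficients with a regular distribution lead to the Poisson process. This was shown by Molchanov \cite{Mo} and Minami \cite{Mi} for Schr\"odinger operators and by Stoiciu \cite{St} on the unit circle. Avila, Last and Simon \cite{ALS} proved equal (clock) spacing on the absolutely continuous spectrum of ergodic Jacobi matrices. Kr\"uger \cite{Kr} found the statistics of an irrational rotation for skew-shift Verblunsky coefficients. The $\mathrm{Sine}_\beta$ processes of random matrix theory were obtained by Killip and Stoiciu \cite{KS}, but from decaying coefficients. These results raise the question of which statistics are possible when the coefficients are stationary.

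The monic orthogonal polynomials $S_n$ of a nontrivial probability measure $\mu$ on the unit circle $\mathcal C$ satisfy
\begin{equation}\label{szego}
S_{n+1}(z)=zS_n(z)-\overline{\alpha}_nS_n^*(z),\qquad S_n^*(z)=z^n\overline{S_n(1/\overline z)},
\end{equation}
with Verblunsky coefficients $|\alpha_n|<1$. We use \cite{Si} for the basic theory. For $|\eta|=1$, the para-orthogonal polynomial $zS_{n-1}-\eta S_{n-1}^*$ has $n$ simple zeros on $\mathcal C$. Closely related polynomials come from
\begin{equation}\label{ttrr}
R_{n+1}(z)=\big[(1+ic_{n+1})z+(1-ic_{n+1})\big]R_n(z)-4d_{n+1}zR_{n-1}(z),\quad n\ge0,
\end{equation}
where $R_{-1}=0$, $R_0=1$, the $c_n$ are real and $\{d_n\}_{n\ge1}$ is a positive chain sequence \cite{Ch}. The link is the following result of Castillo, Costa, Sri Ranga and Veronese \cite{CCRV}.\\

\noindent{\bf Theorem A} {\em Let $\{m_n\}$ be the minimal parameter sequence of $\{d_n\}$, and let $\mu$ have the Verblunsky coefficients
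\[
\alpha_{n-1}=\sigma_{n-1}\,\frac{1-2m_n-ic_n}{1-ic_n},\qquad \sigma_n=\prod_{k=1}^n\frac{1+ic_k}{1-ic_k}.
\]
Then $(z-1)R_n(z)$ is orthogonal to $z,\ldots,z^n$ in $L^2(\mu)$.}\\

Let $\{P_n\}$ be random polynomials with zeros on $\mathcal C$. Take a Borel set $\Sigma\subset(0,2\pi)$ of positive measure and a Borel function $s:\Sigma\to(0,\infty)$, which allows for a nonuniform density of zeros. With $\theta$ uniform on $\Sigma$ and independent of $\{P_n\}$, put
\begin{equation}\label{Xn}
X_n=\sum_{\varphi\in\R:\ P_n(e^{i\varphi})=0}\delta_{\,ns(\theta)(\varphi-\theta)/2\pi}.
\end{equation}
We call $X$ a {\em local limit} of $\{P_n\}$ if $X_n\to X$ in law for some $\Sigma$ and $s$. This includes the case of convergence to $X$ at each fixed $\theta\in\Sigma$. A point process $X$ has {\em density one} if $X[0,L]/L\to1$ almost surely. The {\em clock process} is $\Z+U$, with $U$ uniform on $(0,1)$.

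We call a point process $\Pi$ on $\R^2$ {\em hyperbolic} if it has finite intensity and its law is invariant under all translations and under the maps
\begin{equation}\label{hyp}
(t,x)\mapsto(t/r,\,rx),\qquad r>0.
\end{equation}
Its {\em shadow} is the point process $B\mapsto\Pi([0,1)\times B)$ on $\R$.

Our aim is to prove that {\em the local limits of density one produced by stationary coefficients are exactly the mixtures of the clock process and shadows}, and that every shadow of density one comes from ergodic coefficients in (\ref{ttrr}). This is Theorem \ref{main}. In Section 5 we deduce two restrictions valid for all stationary coefficients: a logarithmic lower bound for the number variance, and the absence of $\mathrm{Sine}_\beta$ statistics for $\beta>2$.

One may think of $t$ as the position of an eigenvector and of $x$ as its eigenvalue. For the Anderson model such planar processes were studied in \cite{KN,GK}, and they are Poisson. The idea of splitting a box into smaller boxes goes back to \cite{Mo,Mi}. Those works justify the splitting by localization estimates. We show that for stationary coefficients it follows from singularity of the spectrum alone.

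%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some preliminary results}

Point processes may have multiple points, and convergence in law refers to the vague topology (see \cite{DV}). We write $X(f)=\int f\,dX$, and $rX$ for the image of $X$ under $x\mapsto rx$.

Let $\alpha_n=\alpha_0\circ T^n$, $n\in\Z$, where $|\alpha_0|<1$ and $T$ is an invertible measure preserving map of a probability space $\Omega$. Let $\lambda_n,\eta_n$ be arbitrary random variables on $\Omega$ of modulus one. We say that
\begin{equation}\label{Pn}
P_n(z)=zS_{n-1}(z)-\eta_nS_{n-1}^*(z),
\end{equation}
with $S_{n-1}$ generated by $\lambda_n\alpha_0,\ldots,\lambda_n\alpha_{n-2}$, are {\em para-orthogonal polynomials with stationary Verblunsky coefficients}.

\begin{lema}\label{reduction}
If $\{(c_n,d_n)\}$ is stationary, then every local limit of $\{R_n\}$ is a local limit of a sequence of the form $(\ref{Pn})$.
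\end{lema}

\proof Let $\{M_n\}$ be the maximal parameter sequence of $\{d_n\}$. For $n\ge1$, the number $M_n\in(0,1)$ is the initial maximal parameter of $\{d_{n+k}\}_{k\ge1}$ (see \cite{Ch}). Hence $\{(c_n,M_n)\}_{n\ge1}$ is stationary. Replace $d_1$ by $M_1$. The $R_n$ are unchanged, and the minimal parameters become $0,M_1,M_2,\ldots$\,.

Let $\zeta$ be uniform on $\mathcal C$ and independent of the coefficients. Then the sequence $\{(\zeta\sigma_{n-1},c_n,M_n)\}$ is stationary. So is $\{\zeta\alpha_n\}$, with $\alpha_n$ as in Theorem A, and we pass to the two-sided extension. By Theorem A, $(z-1)R_n$ is a linear combination of $zS_n$ and $S_n^*$. It vanishes at $1$, so it is a multiple of $zS_n-\eta S_n^*$ with $\eta=S_n(1)/S_n^*(1)$. This is $P_{n+1}$ for the sequence $\{\zeta\alpha_n\}$, with $\lambda_{n+1}=\overline\zeta$. Neither the extra zero nor the change from $n$ to $n+1$ affects a local limit. \qed

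\begin{lema}\label{perturb}
Let $d_j=a_j^2$ with $-1/4\le a_j\le1/4$, zero values being allowed. The zeros of $R_n$ are $e^{i\varphi_j}$ with $0<\varphi_1\le\cdots\le\varphi_n<2\pi$, and the simple ones depend analytically on $(c,a)$. If every $c_k$ and $a_k$ is changed by at most $\delta\le1/10$, keeping $|a_k|\le1/4$, then every $\varphi_j$ moves by at most $20\delta$.
\end{lema}

\proof Let $O$ be the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $a_2,\ldots,a_n$, so that $\|O\|\le1/2$. Put
\[
H(\varphi)=\cot(\varphi/2)\,I-\operatorname{diag}(c_1,\ldots,c_n)+\frac{O}{\sin(\varphi/2)},\qquad 0<\varphi<2\pi .
\]
From (\ref{ttrr}), $R_n(e^{i\varphi})=[2e^{i\varphi/2}\sin(\varphi/2)]^n\det H(\varphi)$. Also
\[
H'(\varphi)=-\frac{I+\cos(\varphi/2)\,O}{2\sin^2(\varphi/2)}\le-\frac{I}{4\sin^2(\varphi/2)} .
\]
Thus the $j$th smallest eigenvalue of $H$ decreases strictly from $+\infty$ to $-\infty$, and $\varphi_j$ is its only zero. Analyticity follows from the implicit function theorem.

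For $0<h\le\pi$ and $\varphi+h<2\pi$, integration gives
\[
H(\varphi)-H(\varphi+h)\ge\frac{\sin(h/2)}{2\sin(\varphi/2)\sin((\varphi+h)/2)}\,I\ge\frac{h}{2\pi\sin(\varphi/2)}\,I .
\]
The perturbed matrix $\widetilde H$ obeys the same inequality, and $\|\widetilde H(\varphi)-H(\varphi)\|\le3\delta/\sin(\varphi/2)$. With $h=20\delta$ we obtain $\widetilde H(\varphi+h)\le H(\varphi)$, and hence $\widetilde\varphi_j\le\varphi_j+h$. The opposite bound follows by symmetry. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The structure of the local limits}

In this section $P_n$ is given by (\ref{Pn}), and probabilities refer to $\Omega\times\Sigma$. Put
\[
g_k^z(w)=z\,\frac{w-\overline\alpha_{k-1}}{1-\alpha_{k-1}w},\qquad G^z_{a,b}=g^z_{b-1}\circ\cdots\circ g_a^z,\quad a<b.
\]
For $z\in\mathcal C$ these are automorphisms of the unit disk. For $\xi,\eta\in\mathcal C$, let $Y^n_{a,b}(\xi,\eta)$ consist of the points $ns(\theta)(\varphi-\theta)/2\pi$ for which $G_{a,b}^{z}(\xi)=\eta$ at $z=e^{i\varphi}$. Choose $\xi_n$ with $g_0^z(\xi_n)=\lambda_nz$. By (\ref{szego}), $G^z_{0,n}(\xi_n)=\lambda_nzS_{n-1}/S_{n-1}^*$, and so
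\[
X_n=Y^n_{0,n}(\xi_n,\lambda_n\eta_n).
\]

Two observations will be used repeatedly. When $s\equiv1$, the expected number of points of $Y^n_{a,b}$ in a fixed interval is $O((b-a)/n)$. Hence these processes are tight if $b-a=O(n)$, whatever $s$ is.

Next, when $s\equiv1$, translating the processes by $y$ amounts to shifting $\theta$ by $-2\pi y/n$. Translations are continuous in $L^1$. Therefore any joint limit of these processes and a fixed random variable on $\Omega\times\Sigma$ is invariant under simultaneous translation of the processes. Including $s(\theta)$ in that variable, we get the same conclusion for every $s$.

For $|\xi|,|\eta|\le1$ and $z\in\mathcal C$, consider
\begin{equation}\label{uv}
u(z)=G^z_{a,b}(\xi),\qquad v(z)=\overline{(G^z_{a,b})^{-1}(\eta)} .
\end{equation}
The function $v$ is obtained from $\overline\eta$ by the maps $w\mapsto(zw+\alpha_{k-1})/(1+\overline\alpha_{k-1}zw)$, $k=b-1,\ldots,a$. So $u$ and $v$ extend to Schur functions, with $u(0)=0$ and $v(0)=\alpha_{a-1}$. They are Blaschke products of degree $b-a$ if $\xi,\eta\in\mathcal C$.

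Each of these maps, and each $g_k^z$, raises by one the order of contact of two Schur functions at the origin. Letting $a\to-\infty$ in $u$ and $b\to\infty$ in $v$, we therefore obtain Schur functions $u_b=u_0\circ T^b$ and $v_a=v_0\circ T^a$, which do not depend on $\xi,\eta$, such that
\begin{equation}\label{contact}
u-u_b\in z^{b-a}H^\infty,\qquad v-v_a\in z^{b-a}H^\infty .
\end{equation}
Almost everywhere on $\mathcal C$,
\begin{equation}\label{section}
u_b=G^z_{a,b}(u_a),\qquad \overline v_b=G^z_{a,b}(\overline v_a).
\end{equation}
Here $v_1$ is the Schur function of the measure $\mu$ with coefficients $\{\alpha_n\}_{n\ge0}$, whose density is $\mu'=(1-|v_1|^2)/|1-zv_1|^2$. Thus the event
\[
A=\{|v_0(e^{i\theta})|<1\}=\{\mu'(\theta)>0\}
\]
is invariant under $T$.

\begin{lema}\label{flat}
Let $a,b$ and the random variables $\xi,\eta$ on $\Omega$ depend on $n$, with $b-a\to\infty$. For every real $x$, the functions $(\ref{uv})$ satisfy
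\[
u(e^{i(\theta+x/n)})-u(e^{i\theta})\to0,\qquad v(e^{i(\theta+x/n)})-v(e^{i\theta})\to0
\]
in probability on $A^c$.
\end{lema}

\proof Let $E\subset\mathcal C$ be the set where $|v_a|=1$, which does not depend on $a$. Let $Q_k$ be the orthogonal projection of $L^2(\mathcal C)$ onto $z^kH^2$. With normalized Lebesgue measure, (\ref{contact}) gives
\begin{equation}\label{L2}
\int_E|v-v_a|^2\le2\operatorname{Re}\int_E(v_a-v)\overline v_a\le4\,\|Q_{b-a}(1_Ev_a)\|_2
\end{equation}
(compare the treatment of singular measures in \cite{Kh}). By stationarity, the expectation of the right side depends only on $b-a$. It tends to zero by dominated convergence. Likewise, the expected $L^2$ distance between $1_Ev_a$ and its rotation by $x/n$ does not depend on $a$ and tends to zero. Since $|1_Ev_a|=1_E$, the claim for $v$ follows.

The same argument proves the claim for $u$ on the event $\{|u_0(e^{i\theta})|=1\}$. It remains to show that this event contains $A^c$, up to a null set. Let $\varrho$ be the hyperbolic distance and $G=G_{0,n}^{z}$, $z=e^{i\theta}$. By (\ref{L2}) with $\eta=0$,
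\[
\varrho(0,G(0))=\varrho(0,G^{-1}(0))\to\infty\quad\mbox{in probability on }A^c .
\]
On the invariant event $\{|u_0|<1\}$, (\ref{section}) gives $\varrho(0,G(0))\le\varrho(0,u_0)+\varrho(0,u_n)$, which is tight by stationarity. The two events are therefore essentially disjoint. \qed

\begin{lema}\label{split}
Let $a<m<b$ and the unimodular random variables $\xi,\eta$ on $\Omega$ depend on $n$. Suppose that $m-a\to\infty$, $b-m\to\infty$ and $b-a=O(n)$. For every continuous $f$ of compact support,
\[
Y^n_{a,b}(\xi,\eta)(f)-Y^n_{a,m}(1,1)(f)-Y^n_{m,b}(1,1)(f)\to0\quad\mbox{in probability on }A^c.
\]
\end{lema}

\proof It suffices to take $s\equiv1$ and to show that, on $A^c$, the counts in any fixed interval $(x,y]$ add up exactly with probability tending to one. By tightness, the conclusion then holds uniformly for the functions $f(r\,\cdot)$ with $r$ in a compact subset of $(0,\infty)$, and this covers general $s$.

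Put $u=G^z_{a,m}(\xi)$ and $v=\overline{(G^z_{m,b})^{-1}(\eta)}$. The processes
\[
Y^n_{a,b}(\xi,\eta),\qquad Y^n_{a,m}(\xi,1),\qquad Y^n_{m,b}(1,\eta)
\]
count the solutions of $uv=1$, $u=1$ and $v=1$, respectively. Let $2\pi\psi$ and $2\pi\chi$ be continuous increasing arguments of $u$ and $v$. The first count minus the other two is the increment, between the two ends of the window, of
\[
\lfloor\psi+\chi\rfloor-\lfloor\psi\rfloor-\lfloor\chi\rfloor .
\]
This quantity depends only on the values $(u,v)\in\mathcal C^2$, and it is locally constant where none of $u,v,uv$ equals $1$.

A Blaschke product carries Lebesgue measure to the harmonic measure of its value at the origin. For $u$, $v$ and $uv$ that value is $0$ or $\alpha_{m-1}$, whose law does not depend on $m$. Hence the probability that one of these functions is within $\varepsilon$ of $1$ at $e^{i\theta}$ tends to zero with $\varepsilon$, uniformly in $n$. By Lemma \ref{flat}, on $A^c$ the values at both ends of the window differ from those at $e^{i\theta}$ by $o(1)$ in probability. So the increment vanishes with probability tending to one.

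To replace $\eta$ by $1$ in $Y^n_{m,b}(1,\eta)$, repeat the argument with $u=G^z_{m,b}(1)$ and the constant $v=\overline\eta$. Only $u=1$ and $uv=1$ now have to be avoided. To replace $\xi$ by $1$, use the constant $u=\xi$ and $v=\overline{(G^z_{a,m})^{-1}(1)}$. \qed

The next lemma is a unit circle counterpart of the theorem of \cite{ALS}. Its first step is the Fatou argument of Last and Simon \cite{LS}.

\begin{lema}\label{clock}
Conditionally on $A$, the processes $X_n$ converge in law to $r(\Z+U)$, where $r>0$ is random and $U$ is uniform on $(0,1)$ and independent of $r$.
\end{lema}

\proof Let $J=\operatorname{diag}(1,-1)$. For $z=e^{i\theta}$, represent $g_k^z$ by
\[
e^{i\theta J/2}\,(1-|\alpha_{k-1}|^2)^{-1/2}\begin{pmatrix}1&-\overline\alpha_{k-1}\\-\alpha_{k-1}&1\end{pmatrix}\in SU(1,1),
\]
and let $B_k=B_k(\theta)$ be the product that represents $G^z_{0,k}$. Then $\operatorname{tr}B_k^*B_k=|s_k^+|^2+|s_k^-|^2$, where $s_k^\pm$ are the orthonormal polynomials of the measures with Schur functions $\pm v_0$. Both measures have positive density on $A$. By Fatou's lemma,
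\begin{equation}\label{fatou}
\liminf_{n\to\infty}\frac1n\sum_{k=1}^n\|B_k\|^2<\infty\quad\mbox{almost surely on }A.
\end{equation}

Fix $\theta$. On $A$, let $C(\omega)\in SU(1,1)$ be the positive matrix that maps $0$ to $\overline v_0$. By (\ref{section}), $K(\omega)=C(T\omega)^{-1}B_1(\omega)C(\omega)$ fixes $0$, so it is diagonal and unitary. We have
\[
B_k=C(T^k\omega)K_kC(\omega)^{-1},\qquad K_k=K(T^{k-1}\omega)\cdots K(\omega).
\]
By (\ref{fatou}) and the ergodic theorem, the conditional expectation of $\|C\|^2$ given the invariant sets is finite on $A$. On each set where it is bounded, apply the ergodic theorem to the map $(\omega,Q)\mapsto(T\omega,K(\omega)Q)$ and the function $Q^*C(\omega)^2Q$. Here $Q$ has the Haar distribution on the diagonal subgroup of $SU(1,1)$. As $Q$ commutes with $K_k$, convergence for one $Q$ gives convergence for $Q=I$. Hence, almost surely on $A$,
\begin{equation}\label{W}
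\frac1n\sum_{k=1}^nB_k^*B_k\to W .
\end{equation}
The matrix $W$ is positive, $\operatorname{tr}JW=0$, and $\kappa=\sqrt{\det W}\ge1$ by Minkowski's determinant inequality.

Since $B_k^{-1}JB_k=JB_k^*B_k$, we have $B_n(\theta+2\pi x/n)=B_n(\theta)E_n(x)$, where
\[
E_n(x)=\exp(\pi ixJB_n^*B_n/n)\cdots\exp(\pi ixJB_1^*B_1/n).
\]
Cut this product into $N$ pieces of nearly equal length. Taking traces in (\ref{W}) controls the sum of the norms in each piece, so each piece equals $I+\pi ixJW/N+O(N^{-2})+o(1)$. Letting $n\to\infty$ and then $N\to\infty$, we get $E_n(x)\to\exp(\pi ixJW)$, locally uniformly in $x$. On $\mathcal C$ the limit is conjugate to the rotation by $2\pi\kappa x$.

For $s\equiv1$, the points of $X_n$ solve an equation $E_n(x)(\xi_n)=\zeta_n$ with $\zeta_n\in\mathcal C$. The argument of the left side increases strictly with $x$. So in every bounded window the solutions are matched, within $o(1)$, with a translate of $\kappa^{-1}\Z$. By the translation invariance noted above, this translate is uniformly distributed in the limit. The lemma follows with $r=s(\theta)/\kappa$. \qed

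\begin{theo}\label{necessary}
Let $X$ be a local limit of $(\ref{Pn})$ with finite intensity, and let $p=\PP(\mu'(\theta)>0)$. Then the law of $X$ is the mixture, with weights $p$ and $1-p$, of the law of a progression $r(\Z+U)$ and the law of a shadow.
\end{theo}

\proof By Lemma \ref{clock} we may suppose that $p<1$. Conditionally on $A^c$, the $X_n$ then converge to a process $X'$ of finite intensity. We work under this conditioning, which preserves stationarity.

Along a subsequence, the families $\{Y^n_{jn,(j+1)n}(1,1)\}_{j\in\Z}$ converge in law to a family $\{Y_j\}_{j\in\Z}$. Its law is invariant under shifts of $j$ and under simultaneous translations of the $Y_j$. Applying Lemma \ref{split} repeatedly to $m^{-1}X_{mn}$, we obtain
\begin{equation}\label{divisible}
Y_0+\cdots+Y_{m-1}\ \mbox{ has the law of }\ m^{-1}X',\qquad m\ge1.
\end{equation}

With $U$ uniform on $(0,1)$ and independent of $\{Y_j\}$, the planar process $\sum_j\delta_{j+U}\otimes Y_j$ is translation invariant and has finite intensity. Let $\Pi_r$ be its image under (\ref{hyp}), which has the same intensity. The strip $[0,r)\times\R$ contains $\lfloor r\rfloor$ or $\lceil r\rceil$ of the lines $t=j+U$. Hence, by (\ref{divisible}), the processes $B\mapsto\Pi_r([0,1)\times B)$ converge in law to $X'$ as $r\to\infty$.

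Average the laws of $\Pi_r$ over $1\le r\le R$ with respect to $dr/(r\log R)$. These averages are tight. Any limit point $\Pi$, as $R\to\infty$, has finite intensity and is invariant under translations and under (\ref{hyp}). Almost surely it has no point on the lines $t=0$ and $t=1$. Its shadow is therefore $X'$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ergodic coefficients with a prescribed local limit}

In this section $X$ is the shadow of a hyperbolic process $\Pi$, and $X$ has density one. We first construct an ergodic sequence of points with local statistics $X$, and then turn these points into zeros.

For random $y_1,\ldots,y_m\in(0,1)$ and $r>0$, put
\[
\langle y_1,\ldots,y_m\rangle_r=\sum_{j=1}^m\delta_{r(y_j-U)},
\]
with $U$ uniform on $(0,1)$ and independent of the $y_j$. Choose nonnegative Lipschitz functions $f_k$ of compact support such that
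\[
D(Y,Y')=\sum_{k\ge1}2^{-k}\big|\E e^{-Y(f_k)}-\E e^{-Y'(f_k)}\big|
\]
metrizes convergence in law. Note that $D\le1$ and that $D$ is convex under mixing of laws. The averages over $U$ of $f(r(y-U))$ and of $|f(r(y-U))-f(r(y'-U))|$ are at most $\|f\|_1/r$ and $\|f'\|_1|y-y'|$. This gives the following stability property.

\begin{itemize}
\item[(S)] For each $\varepsilon>0$ there is $\delta>0$ such that, when $m\le2r$, each of the following operations changes $\langle y_1,\ldots,y_m\rangle_r$ by at most $\varepsilon$ in the distance $D$: adding or removing at most $\delta r$ points, moving every point by at most $\delta/r$, and altering the points on an event of probability at most $\delta$.
\end{itemize}

\begin{lema}\label{palm}
There is a stationary sequence $\{y_j\}$, with each $y_j$ uniform on $(0,1)$, such that $\langle y_1,\ldots,y_{\lfloor r\rfloor}\rangle_r\to X$ as $r\to\infty$.
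\end{lema}

\proof Let $N_r=\Pi([0,r)\times(0,1))$. By (\ref{hyp}), $N_r$ has the law of $X(0,r)$, so $N_r/r\to1$ in probability. By the ergodic theorem the convergence also holds almost surely and in $L^1$, and likewise for negative times. In particular, $\Pi$ has intensity one.

List the points of $\Pi$ in $\R\times(0,1)$ in lexicographic order, with multiplicity, as $(t_j,x_j)$, where $t_0<0\le t_1$. Define the law of $\{y_j\}$ by the Palm formula
\[
\E F(\{y_j\})=\frac1M\,\E\sum_{l=1}^{N_M}F(\{x_{l+j}\}).
\]
The right side does not depend on the positive integer $M$. Letting $M\to\infty$ shows that $\{y_j\}$ is stationary. The variable $y_0$ is uniform because the intensity of $\Pi$ is constant.

Given $U\in(L/r,1-L/r)$, the process $Z_r=\langle x_1,\ldots,x_{N_r}\rangle_r$ has the same law as $X$ on $[-L,L]$, by the invariance of $\Pi$. Thus $Z_r\to X$. For fixed $l$, the index sets $\{l+1,\ldots,l+\lfloor r\rfloor\}$ and $\{1,\ldots,N_r\}$ almost surely differ in $o(r)$ elements. Averaging over $U$ and using dominated convergence, we get, as $r\to\infty$,
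\[
\E\exp\big[-\langle y_1,\ldots,y_{\lfloor r\rfloor}\rangle_r(f_k)\big]=\E\Big[\frac{N_M}M\,e^{-Z_r(f_k)}\Big]+o(1).
\]
Since $N_M/M\to1$ in $L^1$, the lemma follows. \qed

The sequence $\{y_j\}$ need not be ergodic. We obtain an ergodic one by using fresh copies of it on smaller and smaller intervals. Passing to a fresh copy spoils the statistics for a range of $n$, so we arrange that only one small interval is in transition at a time.

\begin{lema}\label{ergodic}
There is an ergodic stationary sequence $\{x_j\}_{j\in\Z}$ of distinct points of $(0,1)$ such that $Z_n=\langle x_1,\ldots,x_n\rangle_n\to X$.
\end{lema}

\proof Given $M\ge2$, mark the integers independently with probability $1/M$, and start an independent copy of $y_1,y_2,\ldots$ at each mark. The resulting sequence $y^M$ is a factor of an independent identically distributed sequence, so it is mixing. Its terms are uniform. On $m$ consecutive indices, its law is within $m/M$ of the law of $\{y_j\}$ in total variation.

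We build a tree of intervals, called cells, with root $(0,1)$. Each cell $I$ receives an integer $M_I\ge2$, chosen below, and an independent copy $y^I$ of $y^{M_I}$. Its children are its $M_I$ equal subintervals. Each cell also has a set of sites $\Lambda_I\subset\Z$, which is $\Z$ for the root. Number the sites of $I$ in increasing order, giving the number $0$ to the last nonpositive one. The site numbered $l$ is passed to the child that contains the point with relative position $y^I_l$ in $I$. The cells that contain the site $j$ shrink to a point, which is $x_j$.

After finitely many such steps the sets $\Lambda_I$ are jointly stationary and ergodic, with densities $|I|$. Indeed, a step is a skew product in which $y^I$ is shifted at each visit to $\{0\in\Lambda_I\}$. Its first return map to that event is the product of an ergodic map and a mixing map, and so it is ergodic. It follows that $\{x_j\}$ is stationary and ergodic, with uniform terms.

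Let $Z_n^I$ be $Z_n$ conditioned on $U\in I$, where $I$ has depth $k$. We claim that
\begin{equation}\label{good}
D(Z_n^I,X)\le2^{-k}\qquad\mbox{for}\quad N_I\le n\le\delta_kM_I,
\end{equation}
where $\delta_k\in(0,1)$ depends only on $k$, and $N_I$ is determined by the integers given to the proper ancestors of $I$. To see this, put $r=n|I|$. Points outside $I$ affect a window $[-L,L]$ with probability at most $2L/r$. The sites of $I$ in $[1,n]$ are numbered $1,\ldots,m$, where $m/r\to1$ in probability at a rate determined by the ancestors. The relative position in $I$ of the $l$th point is within $1/M_I\le\delta_k/r$ of $y_l^I$. Finally, the laws of $y^I$ and $\{y_j\}$ on $\lfloor r\rfloor$ indices differ by at most $\delta_k$. So (S) and Lemma \ref{palm} give (\ref{good}).

Now list the cells as $I_1,I_2,\ldots$ in order of increasing depth, and choose their integers in this order. Let $k(q)$ be the depth of $I_q$, and put $L_q=\delta_{k(q)}M_{I_q}$. Let $\mathcal F_q$ be the finite partition of $(0,1)$ obtained after subdividing $I_1,\ldots,I_{q-1}$. It contains $I_q$, all its cells have depth at least $k(q)$, and their numbers $N_I$ are already determined. Choose $M_{I_q}$ so large that $L_q\ge L_{q-1}+1$ (with $L_0=0$) and $L_q\ge N_I$ for all $I\in\mathcal F_q$.

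If $L_q<n\le L_{q+1}$, then (\ref{good}) applies to every cell of $\mathcal F_q$ except $I_q$. Hence
\[
D(Z_n,X)\le2^{-k(q)}+|I_q|\le2^{1-k(q)}\to0 .
\]

It remains to see that the $x_j$ are distinct. We have $\PP(y_0=y_l)<1$ for every $l\ge1$, since otherwise $\{y_j\}$ would be periodic and $X$ would be empty. Two sites of $I$ at distance $h$ pass to the same child with conditional probability at most
\[
\frac{h+1}{M_I}+\max_{1\le l\le h}\PP\big(|y_0-y_l|\le1/M_I\big).
\]
Since $M_{I_q}\to\infty$, this is bounded away from one at large depths. So the two sites almost surely separate. \qed

\begin{lema}\label{realize}
Let $\{\varphi_j\}_{j\in\Z}$ be an ergodic stationary sequence of distinct points of $(0,2\pi)$. On an extension of the probability space there is an ergodic stationary sequence $\{(c_j,d_j)\}$, with $0<d_j\le1/4$, having the following property. The arguments of the zeros of $R_n$ can be paired with $\varphi_1,\ldots,\varphi_n$ so that the number of pairs differing by more than $320\,n^{-2}$ is $o(n)$ in probability.
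\end{lema}

\proof Give the bond between $j-1$ and $j$ a level $\ell_j\ge1$, with $\PP(\ell_j>k)=2^{-k}$. The levels are independent of one another and of $\{\varphi_j\}$. Cutting all bonds of level greater than $k$ divides $\Z$ into finite intervals, which we call $k$-blocks.

We define numbers $c_j^{(k)}$ for all $j$, and $a_j>0$ for the bonds of level at most $k$, so that each $k$-block has two properties. First, the polynomial generated by (\ref{ttrr}) from the coefficients $c_j^{(k)}$ and $d_j=a_j^2$ inside the block has exactly the zeros $e^{i\varphi_j}$, with $j$ in the block. Second, the Jacobian of the arguments of these zeros with respect to the $c_j^{(k)}$ is nonsingular. The $0$-blocks are single sites, and we take $c_j^{(0)}=\cot(\varphi_j/2)$.

A $k$-block is a union of $(k-1)$-blocks. Give its bonds of level $k$ a common value $a$. For $a=0$ and $c=c^{(k-1)}$, its polynomial is the product of those of the smaller blocks. Since the $\varphi_j$ are distinct, both properties hold there. By the implicit function theorem, for all small $a>0$ there is a vector $c^{(k)}$ with both properties and $|c_j^{(k)}-c_j^{(k-1)}|\le16^{-k}$. Take the largest $a\le16^{-k}$ of the form $2^{-l}$ for which such a vector exists. The admissible vectors are isolated, hence countable in number, so one of them can be selected by a Borel rule that depends only on the data in the block.

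Put $c_j=\lim_kc_j^{(k)}$ and $d_j=a_j^2$. This sequence is a factor of $\{(\varphi_j,\ell_j)\}$, so it is stationary and ergodic. As $0<d_j\le1/4$, $\{d_j\}$ is a positive chain sequence.

Let $k=\lfloor\frac12\log_2n\rfloor$, with $n\ge4$. In $R_n$, replace $c_j$ by $c_j^{(k)}$, and replace $a_j$ by $0$ when $\ell_j>k$. Each coefficient changes by at most $16^{-k}\le16n^{-2}$. By Lemma \ref{perturb}, the arguments of the zeros move by at most $320n^{-2}$. The new polynomial vanishes at $e^{i\varphi_j}$ for every $j$ whose $k$-block lies in $[1,n]$. The remaining indices belong to the two end blocks, and their expected number is $O(2^k)=O(\sqrt n)$. \qed

We can now state the main result.

\begin{theo}\label{main}
For a point process $X$ on $\R$ of density one, the following are equivalent.
\begin{itemize}
\item[\rm(a)] $X$ is a local limit of para-orthogonal polynomials with stationary Verblunsky coefficients.
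\item[\rm(b)] $X$ is a local limit of the polynomials $R_n$ of $(\ref{ttrr})$, for a stationary sequence $\{(c_n,d_n)\}$.
\item[\rm(c)] The law of $X$ is a convex combination of the law of the clock process and the law of the shadow of a hyperbolic point process.
\end{itemize}
If $X$ is itself a shadow, then {\rm(b)} holds with $\{(c_n,d_n)\}$ ergodic, $\Sigma=(0,2\pi)$ and $s\equiv1$.
\end{theo}

\proof Lemma \ref{reduction} shows that (b) implies (a). A local limit is translation invariant, so density one implies intensity one. Theorem \ref{necessary} then shows that (a) implies (c), because a progression $r(\Z+U)$ of density one has $r=1$.

If $X$ is a shadow, apply Lemma \ref{realize} to $\varphi_j=2\pi x_j$, with $x_j$ from Lemma \ref{ergodic}. By (S), the processes (\ref{Xn}) formed with $R_n$ converge to $X$. The clock process is the local limit for $c_n\equiv0$ and $d_n\equiv1/4$, when $R_n(z)=1+z+\cdots+z^n$. A random choice between these two sequences of coefficients is stationary, so (c) implies (b). \qed

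%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further properties of the local limits}

A translation invariant point process $X$ with finite local second moments has a Bartlett spectrum $\Gamma$ (see \cite[Section 8.2]{DV}). This is a symmetric, translation bounded measure such that
\[
\Var X(f)=\int|\widehat f|^2d\Gamma,\qquad\widehat f(\tau)=\int f(x)e^{-2\pi i\tau x}dx,
\]
for Schwartz functions and for indicators of bounded intervals. The same holds in the plane for products of such functions. The mass $\Gamma(\{0\})$ is the variance of $\lim X[0,L]/L$.

\begin{lema}\label{form}
Let $X$ be a shadow with finite local second moments. There is a positive measure $\nu$ on $\R\setminus\{0\}$ such that, for $\tau\ne0$,
\[
d\Gamma(\tau)=|\tau|\,V(1/\tau)\,d\tau,\qquad V(a)=\int(1-\cos2\pi qa)\,d\nu(q).
\]
\end{lema}

\proof Let $\Gamma_2$ be the Bartlett spectrum of $\Pi$, in the variables $(k,\tau)$ dual to $(t,x)$. Testing with $1_{[0,1)}(t)f(x)$ gives
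\[
\Gamma(d\tau)=\int_{k\in\R}\frac{\sin^2\pi k}{\pi^2k^2}\,\Gamma_2(dk,d\tau).
\]
The measure $\Gamma_2$ is invariant under $(k,\tau)\mapsto(rk,\tau/r)$. On $\tau>0$, in the coordinates $q=k\tau$ and $\tau$, it therefore has the form $d\rho(q)\,d\tau/\tau$. Local finiteness at the origin forces $\rho(\{0\})=0$. The formula follows with $d\nu=d\rho/(2\pi^2q^2)$. \qed

The next result is a spectral analogue of Roth's theorem on irregularities of distribution \cite{Ro}.

\begin{theo}\label{roth}
Let $X$ be a local limit of $(\ref{Pn})$ of density one, and let $p=\PP(\mu'(\theta)>0)$. Then
\[
\liminf_{L\to\infty}\frac{\Var X[0,L]}{\log L}\ge\frac{3(1-p)}{8\pi^2}.
\]
\end{theo}

\proof By Theorem \ref{necessary} it suffices to treat a shadow of density one, and we may assume finite second moments. Then $\Gamma(\{0\})=0$.

The measure $\Gamma+\delta_0$ is the Fourier transform of the reduced second moment measure of $X$, which is at least $\delta_0$. The function $F(\tau)=\max(0,1-|\tau|/2)$ satisfies $\widehat F\ge0$ and $\widehat F(0)=2$. Parseval's formula, applied first to Gaussian smoothings of $F$, gives $1+\int F\,d\Gamma\ge2$. Since $V\le2\nu(\R)$,
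\[
1\le2\nu(\R)\int|\tau|F(\tau)\,d\tau=\frac83\,\nu(\R).
\]
On the other hand, by Lemma \ref{form},
\[
\Var X[0,L]\ge\frac1{\pi^2}\int d\nu(q)\int_{1/L}^1(1-\cos2\pi L\tau)\Big(1-\cos\frac{2\pi q}\tau\Big)\frac{d\tau}\tau .
\]
For fixed $q\ne0$ the inner integral is $\log L+O(1)$. Indeed, the terms with one cosine are bounded by integration by parts. In the product term, the substitution $\tau=\sqrt{|q|/L}\,e^w$ produces the phases $4\pi\sqrt{L|q|}\cosh w$ and $4\pi\sqrt{L|q|}\sinh w$, and van der Corput's lemma bounds both integrals. Fatou's lemma now gives the lower limit $\nu(\R)/\pi^2\ge3/(8\pi^2)$. \qed

The circular $\beta$-ensemble consists of $n$ points $e^{i\varphi_j}$ with density proportional to $\prod_{j<l}|e^{i\varphi_j}-e^{i\varphi_l}|^\beta$. The process $\Xi_n$ of the points $n\varphi_j/2\pi+n\Z$ converges in law to $\mathrm{Sine}_\beta$, here normalized to intensity one \cite{KS,VV}.

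\begin{theo}\label{sine}
For $\beta>2$, the process $\mathrm{Sine}_\beta$ is not a local limit of para-orthogonal polynomials with stationary Verblunsky coefficients, nor of $\{R_n\}$ with stationary $\{(c_n,d_n)\}$.
\end{theo}

\proof Put $\gamma=2/\beta<1$ and $p_k=\sum_je^{ik\varphi_j}$. The orthogonality relations of the Jack polynomials give the following (see \cite[Section 4.1]{JM}). For $1\le k\le n$, the ratio $\E|p_k|^2/(\gamma k)$ is a convex combination of the numbers
\[
\prod_{(l,j)\in\lambda}\frac{n+(j-1)\gamma-(l-1)}{n+j\gamma-l}=\prod_{(l,j)\in\lambda}\Big(1+\frac{1-\gamma}{n+j\gamma-l}\Big),
\]
where $\lambda$ runs over the Young diagrams with $k$ cells. For $k\le n/2$ the denominators lie in $[n/2,2n]$, so
\begin{equation}\label{jack}
1+\frac{(1-\gamma)k}{2n}\le\frac{\E|p_k|^2}{\gamma k}\le e^{2k/n}.
\end{equation}

The moments of $\Xi_n[0,1]$ are bounded in $n$. To see this, let $\mathcal Z_n$ be the normalizing constant of the ensemble, and let $\Phi$ be the monic polynomial whose zeros form the ensemble of size $n-h$. By H\"older's inequality and rotation invariance, the $h$th factorial moment is at most a constant times
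\[
\frac{\mathcal Z_{n-h}}{\mathcal Z_n}\;n^{-\beta h(h-1)/2}\;\E|\Phi(1)|^{\beta h}.
\]
The Morris integral \cite[Chapter 4]{Fo} shows that the first factor is $O(n^{-\beta h/2})$ and the last is $O(n^{\beta h^2/2})$. The product is thus bounded.

We may therefore pass to the limit in $\Var\Xi_n(f)=n^{-2}\sum_{k\ne0}|\widehat f(k/n)|^2\,\E|p_k|^2$, for $\widehat f$ smooth and supported in $(-1/2,1/2)$. By (\ref{jack}), the Bartlett spectrum of $\mathrm{Sine}_\beta$ has on this interval a density $K$, with
\begin{equation}\label{K}
\gamma\tau\Big(1+\frac{(1-\gamma)\tau}2\Big)\le K(\tau)\le\gamma\tau e^{2\tau},\qquad0<\tau<1/2 .
\end{equation}
In particular there is no atom at $0$, and $\mathrm{Sine}_\beta$ has density one.

Suppose that it is a local limit. The spectrum of the clock process is carried by the nonzero integers. So Theorem \ref{main} and Lemma \ref{form} give $K(\tau)=\tau V(1/\tau)$ on $(0,1/2)$, with the weight of the shadow absorbed in $\nu$. By (\ref{K}), for almost every $a>2$,
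\[
\gamma+\frac{\gamma(1-\gamma)}{2a}\le V(a)\le\gamma e^{2/a}.
\]
Integrating over $(2,3)$ gives $\int\min(1,q^2)\,d\nu<\infty$. Hence $V$ is continuous and $V(a)\to\gamma$. Average $V$ over $(0,R)$ and let $R\to\infty$. Fatou's lemma shows that $\nu$ is finite, and dominated convergence then gives $\nu(\R)=\gamma$. Thus $\gamma-V(a)=\int\cos2\pi qa\,d\nu(q)$. By positivity of the Fej\'er kernel,
\[
0\le\int_0^R\Big(1-\frac aR\Big)\big(\gamma-V(a)\big)\,da\le-\frac{\gamma(1-\gamma)}2\log R+O(1),
\]
which is false for large $R$. \qed

Two questions remain open. We do not know whether $\mathrm{Sine}_\beta$ is a shadow for $\beta\le2$. We also do not know whether every shadow of density one can be obtained with $\inf d_n>0$, since the sequence in Lemma \ref{realize} has $\inf d_n=0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some examples}

The planar Poisson process is hyperbolic, and its shadow is the Poisson process on the line.

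A large family of examples comes from lattices, whose use in describing local statistics is familiar from number theory \cite{Ma}. Take any probability measure on the lattices of covolume one in $\R^2$ that is invariant under (\ref{hyp}). Choose a lattice from it and translate it by a vector uniform on a fundamental domain. The result is hyperbolic. By Poincar\'e recurrence, almost every such lattice has no nonzero vector on the coordinate axes. The shadow then has density one, by Weyl's equidistribution theorem. So every invariant probability measure of the geodesic flow on the modular surface gives a local limit of (\ref{ttrr}) with ergodic coefficients.

One of these examples shows that the order of growth in Theorem \ref{roth} is sharp. Let $\phi=(1+\sqrt5)/2$ and
\[
\mathcal L=5^{-1/4}\big\{(j+l\phi,\ j-l/\phi):\ j,l\in\Z\big\}.
\]
This lattice has covolume one and is preserved by (\ref{hyp}) with $r=\phi^2$. Its nonzero vectors satisfy $|tx|\ge1/\sqrt5$, and so do those of its dual. Apply (\ref{hyp}) with $\log r$ uniform on $(0,2\log\phi)$, translate uniformly, and let $X$ be the shadow. Distinct points of $X$ are more than $1/\sqrt5$ apart.

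Given $r$, the count $X[0,L]$ has mean $L$. By Poisson summation, its variance is the sum of
\[
\frac{\sin^2\pi k}{\pi^2k^2}\cdot\frac{\sin^2\pi L\tau}{\pi^2\tau^2}
\]
over the nonzero dual vectors $(k,\tau)$. Consider those for which $\max(1,|k|)$ is of order $2^j$ and $\max(1,L|\tau|)$ is of order $2^l$. Because $|k\tau|\ge1/\sqrt5$ on the dual lattice, their number is $O(2^{j+l}/L)$, and there are none unless $2^{j+l}\ge cL$ for an absolute $c>0$. Each contributes $O(L^24^{-j-l})$. Summing over $j,l\ge0$ gives $\Var X[0,L]=O(\log L)$.

By Theorem \ref{main}, this $X$ is the local limit for an ergodic sequence $\{(c_n,d_n)\}$. Its Bartlett spectrum has no atoms, so $p=0$ in Theorem \ref{necessary}, and the associated measure is almost surely singular. Hence ergodic coefficients with singular spectrum can give zeros with hard-core repulsion and a number variance of exact order $\log L$.

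\end{document}
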